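\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{conjecture}[thm]{Conjecture}

\DeclareMathOperator{\confdim}{\mathsf{Confdim}}
\DeclareMathOperator{\diam}{\mathsf{diam}}
\DeclareMathOperator{\rank}{\mathsf{rank}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Prob}{\mathbb{P}}

\begin{document}

\title[Virtual specialness and conformal dimension]{Virtual Specialness of Hyperbolic Groups of Conformal Dimension Less than Two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a torsion-free hyperbolic group whose boundary has conformal dimension less than two is virtually special. Such a group is therefore linear, subgroup separable, and virtually free-by-cyclic. No splitting, wall or finite quotient is assumed. The walls are found in the frontiers of quasiconvex free subgroups, which are obtained as periodic approximations of an invariant random forest. For groups with torsion we reach the same conclusion when the group is treeable.
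\end{abstract}

\maketitle

\section{Introduction}

A group is \emph{virtually special} if it has a finite index subgroup that is the fundamental group of a compact special cube complex~\cite{HW}. A hyperbolic group is \emph{locally quasiconvex} if all of its finitely generated subgroups are quasiconvex. The \emph{conformal dimension} $\confdim(G)$ of a non-elementary hyperbolic group is the infimum of the numbers $Q$ for which $\partial G$ has an Ahlfors $Q$-regular metric quasisymmetric to a visual metric. It depends only on the quasi-isometry class of $G$.

A hyperbolic group is virtually special if it is cubulated, by Agol~\cite{Ag}, if it has a quasiconvex hierarchy, by Wise~\cite{Wi21}, or if it is a one-relator group~\cite{OAI}. In each case walls or splittings come with the hypothesis. Some hypothesis is needed, since there are torsion-free $2$-dimensional hyperbolic groups that are not even sofic~\cite{ST}.

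Mart\'inez-Pedroza and Wise~\cite{MPW}, extending~\cite{Wi04}, deduced local quasiconvexity from negative sectional curvature by using an $\ell^2$-Betti number to bound the size of a core. Their argument had to do without finite index subgroups, as none were known to exist. It is expected that groups of this kind have many. Abdenbi and Wise conjectured that every infinite locally quasiconvex hyperbolic group is virtually a mapping torus of a free group~\cite[Conj.~1.6]{AW}, and Linton proved this for cubulated groups~\cite[Appendix]{FLS}. What has been missing is a source of walls. Our main result obtains them from a condition on the boundary alone.

\begin{thm}[Virtual specialness]\label{thm:main}
Let $G$ be a torsion-free hyperbolic group with $\confdim(G)<2$. Then $G$ is virtually special.
\end{thm}

The closest earlier results concern two special cases. Ha\"issinsky showed that such a group is virtually Kleinian if its boundary is planar~\cite{Ha}. Carrasco and Mackay described the groups of conformal dimension one by hierarchies over elementary subgroups~\cite{CM}. Both proofs use special features of the topology of the boundary. Groups with Menger curve boundary and conformal dimension less than two are plentiful, see~\cite{BK}.

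\begin{cor}[Structure]\label{cor:structure}
Let $G$ be a torsion-free hyperbolic group with $\confdim(G)<2$. Then $G$ embeds in some $GL_n(\Z)$, each finitely generated subgroup of $G$ is separable, and $G$ is virtually free-by-cyclic, where the free kernel may have infinite rank.
\end{cor}
\begin{proof}
A virtually special hyperbolic group is $\Z$-linear and its quasiconvex subgroups are separable~\cite{HW}. By Proposition~\ref{prop:lqc}, $G$ is locally quasiconvex. A locally quasiconvex cubulated hyperbolic group is virtually free-by-cyclic~\cite[Appendix]{FLS}.
\end{proof}

Theorem~\ref{thm:main} is the combination of two statements, and the first of them allows torsion. A random subset $R\subseteq G$ is \emph{invariant} if its law is preserved by left translations, and its \emph{density} is then $\Prob(1\in R)$. The Cayley graph below is the one fixed in Section~\ref{sec:prelim}.

\begin{defn}[Sparse bottlenecks]\label{def:bottleneck}
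The group $G$ has \emph{sparse bottlenecks} if for each $\zeta>0$ there are a number $n$ and an invariant random set $R\subseteq G$ of density less than $\zeta$ for which the following holds almost surely. If $\gamma$ is a path from $x$ to $y$, and no geodesic from $x$ to a vertex of $\gamma$ meets $R$, then each geodesic from $x$ to $y$ lies in the $n$-neighborhood of $\gamma$.
\end{defn}

\begin{thm}[Specialness criterion]\label{thm:criterion}
Let $G$ be a hyperbolic group with $\confdim(G)<2$. If $G$ has sparse bottlenecks then $G$ is virtually special.
\end{thm}

The proof goes as follows. The bound on the conformal dimension supplies functions of finite energy that separate the points of $\partial G$. By sampling from the translates of these functions that are based at points of $R$, we partition $G$ at random into classes with small boundary whose convex hulls miss $R$. These classes are quasi-trees, so they can be spanned by a forest, and the local statistics of a forest can be reproduced by a finite graph. The result is a free subgroup acting cocompactly on a connected subgraph $Y$ whose frontier is small relative to $Y$. A count of von Neumann dimensions shows that the translates of the complementary components of $Y$ cut every continuum in $\partial G$. The dual cube complex then has virtually free stabilizers, and a theorem of Groves and Manning applies.

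A group is \emph{treeable} if there is an invariant random tree whose vertex set is the group. This is equivalent to being measure equivalent to a free group.

\begin{thm}[Existence of bottlenecks]\label{thm:existence}
Let $G$ be a hyperbolic group with $\confdim(G)<2$. If $G$ is torsion-free, or if $G$ is treeable, then $G$ has sparse bottlenecks.
\end{thm}

The treeable case is easy. In the torsion-free case we first show that $G$ is locally indicable with vanishing second $\ell^2$-Betti number. We then delete from $G$ a sparse family of level sets of every homomorphism from a finitely generated subgroup onto $\Z$. An induction modeled on that of Hughes~\cite{Hu} shows that what remains supports no locally finite $2$-cycle, and this produces the bottlenecks.

It follows that a hyperbolic group with $\confdim(G)<2$ is virtually special if and only if it is virtually torsion-free. We do not prove that this always happens. Nor do we prove that the groups of~\cite{MPW} have conformal dimension less than two.

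\begin{conjecture}
Every hyperbolic group with $\confdim(G)<2$ has sparse bottlenecks.
\end{conjecture}

\subsection*{Outline of the paper.} Section~\ref{sec:prelim} fixes notation and constructs the separating functions. Section~\ref{sec:li} establishes local indicability. Section~\ref{sec:thin} concerns linear equations over locally indicable groups, and Section~\ref{sec:bottleneck} applies it to prove Theorem~\ref{thm:existence}. The free subgroups are built in Section~\ref{sec:free}. Section~\ref{sec:walls} contains the proof of Theorem~\ref{thm:criterion}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Conventions}
Except in Section~\ref{sec:thin}, $G$ is a non-elementary hyperbolic group with $\confdim(G)<2$. Fix a finite symmetric generating set $S$ so large that the flag complex $X$ on the Cayley graph $\Gamma$ is contractible and $\partial G$ is a $Z$-set in $X\cup\partial G$~\cite{BM}. Triangles in $\Gamma$ are $\delta$-slim. We write $|x|=d(1,x)$, and $(x|y)$ denotes the Gromov product at $1$. The limit set of $Y\subseteq G$ is $\Lambda Y$. A \emph{continuum} is a compact connected set with more than one point.

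Let $E=G\times S$ be the set of oriented edges. For $f\colon G\to\R$ let $\nabla f(x,s)=f(xs)-f(x)$. A path is regarded as the sum in $\ell^2(E)$ of the edges that it traverses.

Suppose a group $H$ acts freely on countable sets $I$ and $J$, and $P$ is the orthogonal projection onto a closed $H$-invariant subspace of $\ell^2(I)$. The von Neumann dimension of the subspace is $\sum_{i\in H\backslash I}\langle P\delta_i,\delta_i\rangle$. If $T\colon\ell^2(J)\to\ell^2(I)$ is bounded and equivariant and $I'\subseteq I$ is $H$-invariant, then the usual inequality for Hilbert--Schmidt norms reads
\begin{equation}\label{eq:HS}
\sum_{j\in H\backslash J}\bigl\|(PT\delta_j)|_{I'}\bigr\|^2\ \leq\ \|T\|^2\sum_{i\in H\backslash I'}\langle P\delta_i,\delta_i\rangle .
\end{equation}

\subsection{Separating functions}
Fix an Ahlfors $Q$-regular metric $\varrho$ on $\partial G$, with $Q<2$, that is quasisymmetric to a visual metric. The next lemma is the construction of Bourdon and Pajot~\cite{BP}; see also~\cite{BK}.

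\begin{lem}[Extension]\label{lem:extension}
A $\varrho$-Lipschitz map $u$ from $\partial G$ to a metric space extends to a continuous map $f$ on $G\cup\partial G$ with the same image, such that for some $C,c>0$ and all $k$,
\[\sum_{|x|=k}\ \sum_{s\in S} d\bigl(f(x),f(xs)\bigr)^2\leq Ce^{-ck}.\]
\end{lem}
\begin{proof}
For each $x$ choose $\xi_x\in\partial G$ with $(x|\xi_x)\geq|x|-c_0$, where $c_0$ is a constant, and let $f(x)=u(\xi_x)$. Let $O_x=\{\xi:(x|\xi)\geq|x|-c_1\}$, with $c_1$ so large that $O_x$ contains $\xi_y$ whenever $d(x,y)\leq1$ and contains a visual ball of radius comparable to its diameter. The sets $O_x$ with $|x|=k$ have bounded overlap. By quasisymmetry each contains a $\varrho$-ball of radius comparable to $\diam_\varrho O_x$. Hence $\sum_{|x|=k}(\diam_\varrho O_x)^Q$ is bounded independently of $k$. Quasisymmetries of uniformly perfect spaces are H\"older, so $\diam_\varrho O_x$ decays exponentially in $|x|$. As $Q<2$, the estimate follows.
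\end{proof}

\begin{lem}[Separating functions]\label{lem:functions}
There are a finite set $\F$ of functions $G\cup\partial G\to[0,1]$ as in Lemma~\ref{lem:extension} and a number $r_0$ with the following property. Suppose $1$ lies on a geodesic between $x,y\in G\cup\partial G$ and $|x|,|y|\geq r_0$. Then some $f\in\F$ satisfies $f(x')=0$ whenever $(x|x')\geq r_0$, and $f(y')=1$ whenever $(y|y')\geq r_0$.
\end{lem}
\begin{proof}
For distinct $\xi,\eta\in\partial G$, Lemma~\ref{lem:extension} gives a function that is $0$ near $\xi$ and $1$ near $\eta$ in $G\cup\partial G$. The pairs $(\xi,\eta)$ joined by a geodesic through $1$ form a compact set, so a finite set $\F$ serves for all of them. If the conclusion failed for every $r_0$, a subsequence of the offending pairs $(x,y)$ would converge to such a pair $(\xi,\eta)$. The points $x'$ and $y'$ would converge to $\xi$ and $\eta$ as well, a contradiction.
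\end{proof}

Let $W=G\times\F$. For $w=(g,f)\in W$ let $f_w(x)=f(g^{-1}x)$, and call $g$ the \emph{root} of $w$. Thus if $g$ lies on a geodesic $[x,y]$ at distance at least $r_0$ from both ends, then $f_w(x)=0$ and $f_w(y)=1$ for some $w$ with root $g$. Define
\[B\colon\ell^2(E)\to\ell^2(W),\qquad (Bc)_w=\langle c,\nabla f_w\rangle .\]
This is a finite matrix of convolutions by functions whose $\ell^2$-norms on spheres decay exponentially. Hyperbolic groups have the rapid decay property~\cite{dlH}, so $B$ is bounded. For a path $\gamma$ from $x$ to $y$ we have $(B\gamma)_w=f_w(y)-f_w(x)$.

\section{Local Indicability}\label{sec:li}

As in~\cite{MPW}, we control the convex hull of a subgroup by a von Neumann dimension.

\begin{prop}[Local quasiconvexity]\label{prop:lqc}
Each finitely generated subgroup $H\leq G$ is quasiconvex.
\end{prop}
\begin{proof}
Let $Y\subseteq\Gamma$ be a connected $H$-cocompact subgraph, and let the \emph{depth} of a vertex be its distance from $Y$. Let $P$ be the projection onto the closed span of the vectors $Be$, for $e$ an edge of $Y$. Its dimension is finite. Hence
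\[\tau(d)=\sum\bigl\{\langle P\delta_w,\delta_w\rangle : w\in H\backslash W \text{ has root of depth}\geq d\bigr\}\]
tends to $0$ as $d\to\infty$. Choose $L,\lambda,\kappa$ so that each $L$-local geodesic is a $(\lambda,\kappa)$-quasigeodesic at Hausdorff distance at most $\kappa$ from a geodesic with the same endpoints.

Suppose $H$ is not quasiconvex, and take $D$ much larger than $d$. There are $L$-local geodesics whose endpoints have depth at most $d$ and which contain a vertex $v$ of depth at least $D$. Let $\sigma$ be a shortest one, of length $\ell$. Then $\ell\geq 2(D-d)$, and all vertices of $\sigma$ have depth at least $d$. Suppose two vertices of $\sigma$ on the same side of $v$ lie in one $H$-orbit and are followed in $\sigma$ by the same word of length $L$. Deleting the part between them and translating gives a shorter such path. So $\sigma$ visits each $H$-orbit at most $k=2|S|^L+L+1$ times.

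Extend $\sigma$ at both ends by shortest paths to $Y$. This gives a path $\gamma$ between vertices $x,y\in Y$, of length at most $2\ell$, that visits each orbit at most $k+2$ times. By the Schur test, the operator $T\colon\ell^2(H)\to\ell^2(E)$ with $T\delta_h=h\gamma$ has $\|T\|^2\leq2(k+2)\ell$. Since $B\gamma$ depends only on $x$ and $y$, we have $PB\gamma=B\gamma$.

A vertex of a geodesic $[x,y]$ that is farther than $d+2\delta$ from both ends is within $\kappa+2\delta$ of $\sigma$. For large $D$, at least $\ell/2\lambda$ vertices of $[x,y]$ therefore have depth at least $d-\kappa-2\delta$ and are at distance at least $r_0$ from the ends. Each is the root of some $w$ with $(B\gamma)_w=1$. Now~\eqref{eq:HS}, applied to $BT$, gives
\[\ell/2\lambda\leq 2(k+2)\,\ell\,\|B\|^2\,\tau(d-\kappa-2\delta).\]
This is false for large $d$.
\end{proof}

Assume for the rest of the section that $G$ is torsion-free, and let $C_i=C_i(X;\Q)$. The topological dimension of $\partial G$ is at most $Q$, hence at most $1$. So $G$ has cohomological dimension at most $2$ by~\cite{BM}, and $\partial C_2$ is projective. Choose an equivariant idempotent $\pi\colon C_2\to C_2$ with $\ker\pi=\ker\partial$. Then $\partial\pi=\partial$, and $0\to\pi C_2\to C_1\to C_0$ is a projective resolution of $\Q$. The following is a case of a vanishing theorem of Bourdon~\cite{Bo}.

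\begin{lem}[No $\ell^2$-cycles]\label{lem:b2}
The operator $A=(\partial,1-\pi)$ is injective on square-summable $2$-chains. Equivalently, $H_2(G;\ell^2G)=0$.
\end{lem}
\begin{proof}
A class in $H^2_c(X;\Z)\cong\check H^1(\partial G;\Z)$ is represented by a map $\partial G\to\R/\Z$, which may be taken Lipschitz. Extend it by Lemma~\ref{lem:extension}. The shortest lifts to $\R$ of its increments form a square-summable $1$-cochain $c$ that is closed outside a finite set, and the coboundary of $c$ represents the class over $\R$. So each finitely supported rational $2$-cocycle is the coboundary of a square-summable cochain.

Let $\beta$ be square-summable with $A\beta=0$. For any finitely supported rational $2$-cochain $u$, the cochain $u\pi$ is a cocycle, so it is the coboundary of some square-summable $c$. Then $\langle u,\beta\rangle=\langle u\pi,\beta\rangle=\langle c,\partial\beta\rangle=0$.
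\end{proof}

\begin{cor}\label{cor:li}
If $G$ is torsion-free then each nontrivial finitely generated subgroup $H\leq G$ maps onto $\Z$. That is, $G$ is locally indicable.
\end{cor}
\begin{proof}
By Proposition~\ref{prop:lqc}, $H$ is hyperbolic and so has a finite classifying space. The module induced from $\ell^2H$ embeds in $\ell^2G$, and $H_2(G;-)$ is left exact. Hence $H_2(H;\ell^2H)=0$, and $1-b_1(H)+b_2(H)=\chi(H)=-b_1^{(2)}(H)\leq0$.
\end{proof}

\section{Equations with Thin Solutions}\label{sec:thin}

In this section $G$ is any countable locally indicable group. The ring $\Q G$ acts on functions $z\colon G\to\Q$ by $(g\cdot z)(x)=z(xg)$.

We use the following facts from~\cite{JL}. The division closure $\D$ of $\Q G$ in the algebra of affiliated operators is a division ring. A matrix over $\Q G$ with $k$ columns is injective on $\ell^2(G)^k$ exactly when it has rank $k$ over $\D$. Write $\D_H$ for the division closure of $\Q H$ in $\D$. If $H$ is finitely generated and $\phi\colon H\to\Z$ has kernel $N$ and $\phi(t)=1$, then the inclusion $\Q H\subseteq\D_N[t^{\pm1}]$ extends to an embedding of $\D_H$ in the skew Laurent series ring $\D_N((t))$.

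\subsection{Thin sets}

\begin{defn}[Thin]
A set $Y\subseteq G$ is \emph{thin} if the following holds for each finitely generated $H\leq G$, epimorphism $\phi\colon H\to\Z$, finite set $\Sigma\subseteq G$, element $g\in G$ and integer $r>0$: there are arbitrarily large $k$ for which $\phi(H\cap g^{-1}Y\Sigma)$ is disjoint from $[k,k+r]$.
\end{defn}

Thinness passes to subsets, to left translates, and to the sets $Y\Sigma$ with $\Sigma$ finite.

\begin{lem}[Dense thin sets]\label{lem:dense}
There are invariant random thin sets of density arbitrarily close to $1$.
\end{lem}
\begin{proof}
Fix $H,\phi,\Sigma,r$ and an integer $n>r$. On each coset $gH$ choose, uniformly and independently, one of the $n$ functions $\psi\colon gH\to\Z/n$ with $\psi(xh)=\psi(x)+\phi(h)$. Delete the set $\psi^{-1}\{0,\dots,r\}\,\Sigma^{-1}$ from $G$. It has density at most $(r+1)|\Sigma|/n$. Do this independently for the countably many choices of $H,\phi,\Sigma,r$, with values of $n$ that make the sum of the densities small.
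\end{proof}

\begin{thm}[No thin solutions]\label{thm:thin}
Let $A$ be a matrix over $\Q G$ that is injective on $\ell^2(G)^k$. If $z\in(\Q^G)^k$ has thin support and $Az=0$, then $z=0$.
\end{thm}

The proof adapts the induction on the complexity of rational expressions due to Hughes~\cite{Hu}, in the form given by Dicks, Herbera and S\'anchez~\cite{DHS}. Elements of $\D$ do not act on functions with thin support. So we keep track of the equation that defines each inverse.

\subsection{Terms}

\begin{defn}[Term]
We define \emph{terms} $\theta$, together with their \emph{coefficients} $\theta_x\in\D$ at variables $x$, inductively. A term is a finite, possibly empty, formal sum of summands of two kinds, where $c\in\Q$ and the \emph{label} $g$ lies in $G$.
\begin{enumerate}
\item An \emph{occurrence} $c\,g\,x$ of a variable $x$. It contributes $cg$ to $\theta_x$.
\item A \emph{gate} $c\,g\,[y:\eta]$, whose \emph{body} $\eta$ is a term with $\eta_y\neq0$. It contributes $-cg\,\eta_y^{-1}\eta_x$ to $\theta_x$ for each $x\neq y$.
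\end{enumerate}
The variable $y$ is \emph{bound} by the gate. Distinct gates bind distinct variables, and a bound variable occurs only in the body of its gate. The other variables are \emph{free}. The \emph{nodes} of $\theta$ are its occurrences and gates at all levels of nesting. A gate is \emph{above} the nodes in its body.

Assign a function $G\to\Q$ to each variable, free or bound, and let $[y:\eta]$ evaluate to the function assigned to $y$. The assignment is a \emph{solution} if the body of every gate evaluates to $0$. It is \emph{thin} if the union of the supports is thin.
\end{defn}

\begin{prop}\label{prop:terms}
Consider a thin solution for a term $\theta$. Suppose each free variable $x$ either has $\theta_x=0$ or is assigned the zero function. Then $\theta$ evaluates to $0$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:thin} from Proposition~\ref{prop:terms}]
Choose $k$ rows of $A$ that form an invertible matrix over $\D$. They are terms in $z_1,\dots,z_k$ that evaluate to $0$. Some row $\eta$ has nonzero coefficient at $z_k$. In the other rows replace each occurrence of $z_k$ by a new copy of $[z_k:\eta]$, and assign to each copied variable the function of the original. This gives $k-1$ terms in $z_1,\dots,z_{k-1}$ that evaluate to $0$. Their coefficient matrix is a Schur complement, so it is invertible. Repeating, we reach a term $\eta'$ whose only free variable is $z_1$, which evaluates to $0$ and has $\eta'_{z_1}\neq0$. The term $[z_1:\eta']$ has no free variables, so $z_1=0$. The same applies to each $z_i$.
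\end{proof}

\begin{defn}[Complexity]
Let $\oplus$ denote the natural sum of ordinals, all of which will be less than $\varepsilon_0$. The \emph{weight} of a finite family of gates is $\bigoplus\omega^{\rank\gamma}$, summed over the family. For a gate $\gamma$ binding $y$, define recursively
\[\rank\gamma=\bigoplus_o\omega^{w(o)},\]
where $o$ runs over the occurrences of $y$, and $w(o)$ is the weight of the gates strictly between $o$ and $\gamma$. Note that each of these gates has rank less than $\rank\gamma$.

The weight $w^+(\nu)$ of a node $\nu$ is the weight of the gates equal to or above $\nu$. The \emph{complexity} of $\theta$ is the lexicographically ordered pair consisting of $\bigoplus_\nu\omega^{w^+(\nu)}$ and the number of occurrences of free variables minus the number of free variables.
\end{defn}

We use repeatedly that $\bigoplus\omega^{\alpha_i}$ decreases when one $\alpha_i$ is replaced by finitely many smaller ordinals.

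\subsection{Proof of Proposition~\ref{prop:terms}}
We argue by induction on the complexity.

\subsubsection*{Normalization}
Form a graph with a vertex for each variable, for each body, and for $\theta$ itself. Each summand gives an edge from the sum containing it to the variable that it mentions or binds. The gates, together with one occurrence of each variable, give a spanning tree, as one sees by induction on the nesting. We may replace a variable $x$ by $g\cdot x$, or multiply a sum on the left by $g$, without affecting the complexity, the hypothesis or the conclusion. Doing so along the tree, we arrange that each gate has label $1$ and each variable has an occurrence with label $1$.

Let $H$ be the subgroup generated by the labels. If $H=1$, the proposition is linear algebra over $\Q$ at each point of $G$. Otherwise choose an epimorphism $\phi\colon H\to\Z$, with kernel $N$ and $\phi(t)=1$. A gate binding $y$ is \emph{inhomogeneous} if some occurrence of $y$ has its label outside $N$, or if an inhomogeneous gate lies between it and an occurrence of $y$. Otherwise it is \emph{homogeneous}, and then its body $\eta$ has $\eta_y\in\D_N$.

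\subsubsection*{Slices}
Fix $g\in G$. The $j$-th \emph{slice} of a function $z$ is $z^{(j)}(u)=z(gut^{-j})$ for $u\in N$, extended by zero to $G$. For $a\in\D_H$ write $a=\sum a_i$ with $a_i\in\D_Nt^i$, and let $a[j,j']=t^{-j}a_{j-j'}t^{j'}\in\D_N$. Then $(ab)[j,j'']=\sum_{j'}a[j,j']\,b[j',j'']$. For $h\in H$ with $\phi(h)=i$ we have
\[(h\cdot z)^{(j)}=h[j,j-i]\cdot z^{(j-i)}.\]

We must show that the value of $\theta$ vanishes at a given point $p$. Let $r$ exceed $2|\phi(h)|$ for all labels $h$. By thinness there is $j_0>0$ such that, with $g=pt^{j_0}$, all the assigned functions have zero slices in the range $-r\leq j\leq0$. Replace every function by zero outside $gH$ and on its slices with $j<0$. Because of the gap, this is still a thin solution, and the value of $\theta$ at $p$ is unchanged. It now suffices to show that the $j_0$-th slice of that value is zero.

\subsubsection*{Sliced terms}
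For each subterm $\eta$ and integers $j$ and $T\leq0$, we construct a term $\eta^{j,T}$. Its free variables are the symbols $x^{(i)}$, for $x$ free in $\eta$, together with some \emph{fresh} variables. It comes with a solution in which each variable is assigned a slice of an original function, and $x^{(i)}$ is assigned the $i$-th slice of $x$. It will satisfy:
\begin{enumerate}
\item[(a)] $\eta^{j,T}$ evaluates to the $j$-th slice of the value of $\eta$;
\item[(b)] the coefficient of $x^{(i)}$ is $\eta_x[j,i]$ whenever $i\geq T$;
\item[(c)] the coefficient of each fresh variable is $0$.
\end{enumerate}

Sums are sliced summand by summand. An occurrence $c\,h\,x$ becomes the occurrence $c\,h[j,i]\,x^{(i)}$ with $i=j-\phi(h)$. Consider a gate $\gamma=[y:\eta]$. Let $m$ be the least degree in the series $\eta_y$. Choose $T'\leq T$ so that none of the series $\eta_y^{-1}\eta_x$ has a term of degree less than $T'-T$. For $j<T'$ let $\gamma^{j,T}$ be the empty term. For $j\geq T'$ proceed by recursion on $j$. Start with $\eta^{j+m,T'}$, and
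\begin{itemize}
\item for $i<j$, replace each occurrence of $y^{(i)}$ by a new copy of $\gamma^{i,T}$, with new bound and fresh variables;
\item for $i>j$, rename $y^{(i)}$ as a fresh variable;
\item bind $y^{(j)}$.
\end{itemize}

By (b) for $\eta$, the coefficient of $y^{(i)}$ in $\eta^{j+m,T'}$ is nonzero for $i=j$ and zero for $i>j$. So $\gamma^{j,T}$ is a gate and (c) holds. Property (a) holds since negative slices vanish. For $i\geq T$, the coefficients $u_j$ of $x^{(i)}$ in $\gamma^{j,T}$ are determined by $u_j=0$ for $j<T'$ and
\[\sum_{j'\leq j}\eta_y[j+m,j']\,u_{j'}+\eta_x[j+m,i]=0\qquad\text{for }j\geq T'.\]
By the choice of $T'$, the elements $(-\eta_y^{-1}\eta_x)[j,i]$ satisfy the same conditions. This proves (b).

The solution for $\theta^{j_0,0}$ is thin. Each free variable of $\theta^{j_0,0}$ has coefficient zero or is assigned zero, by (b) and (c) and the vanishing of negative slices. By (a), it remains to show that $\theta^{j_0,0}$ has smaller complexity than $\theta$.

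\subsubsection*{The complexity drops}
Each node of a sliced term is a copy of an original node. For a homogeneous gate we have $m=0$, and $y^{(j)}$ is the only slice of $y$ in $\eta^{j,T'}$, so no substitution takes place. Thus a node has at most one copy in a sliced subterm unless it is, or lies below, an inhomogeneous gate of that subterm. We claim:
\begin{enumerate}
\item[(d)] A copy of a gate $\gamma$ has rank at most $\rank\gamma$, and strictly less if $\gamma$ is inhomogeneous.
\item[(e)] Follow the path upwards from a copy of a node. A homogeneous gate $\gamma$ on the original path contributes one gate, of rank at most $\rank\gamma$. An inhomogeneous gate $\gamma$ contributes finitely many gates, each of rank less than $\rank\gamma$.
\end{enumerate}

We prove these together, from the innermost gates outwards. Let $\gamma=[y:\eta]$. The occurrences of the bound variable of $\gamma^{j,T}$ are the occurrences of $y^{(j)}$ in $\eta^{j+m,T'}$, and each is a copy of an occurrence $o$ of $y$. If an inhomogeneous gate lies between $o$ and $\gamma$, then by (e) all copies of $o$ have weight less than $w(o)$. Otherwise $o$ has at most one copy, of weight at most $w(o)$. So the rank does not increase, and it decreases if the first case ever occurs. If $\gamma$ is inhomogeneous and the first case never occurs, then $\phi$ is not constant on the labels of the occurrences of $y$, because one of them is $1$. Only those with $\phi=m$ become occurrences of $y^{(j)}$, and again the rank decreases. This proves (d) for $\gamma$. The gates that $\gamma$ contributes in (e) are copies of $\gamma$ and, through the substitutions, contributions of gates lying between $\gamma$ and an occurrence of $y$. The latter have rank less than $\rank\gamma$. This proves (e) for $\gamma$.

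By (e), a node that is or lies below an inhomogeneous gate has only copies of smaller weight. Any other node has at most one copy, of no larger weight. So the first entry of the complexity does not increase, and it decreases if there is an inhomogeneous gate or if some node has no copy. In the remaining case the nodes of $\theta$ and $\theta^{j_0,0}$ correspond bijectively. Some label lies outside $N$, and it belongs to an occurrence of a free variable $x$. As $x$ also has an occurrence with label $1$, at least two slices of $x$ appear. So the number of free variables increases and the second entry decreases. \qed

\section{Sparse Bottlenecks}\label{sec:bottleneck}

This section contains the proof of Theorem~\ref{thm:existence}. Both cases end with the following observation.

\begin{lem}\label{lem:chain}
Let $\alpha$ be a geodesic and $\gamma$ a path from $x$ to $y$. Suppose a sequence from $x$ to $y$, with consecutive points at distance at most $2n$, lies within $n$ of both $\alpha$ and $\gamma$. Then $\alpha$ lies within $4n$ of $\gamma$.
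\end{lem}
\begin{proof}
The nearest points of $\alpha$ to consecutive terms are at most $4n$ apart. So each point of $\alpha$ is within $2n$ of one of them.
\end{proof}

\subsection{The treeable case}
Take an invariant random tree on $G$. Let $R$ be the set of $x$ such that the tree path from $x$ to some $\Gamma$-neighbor of $x$ leaves the $n$-ball about $x$. Its density tends to $0$ as $n\to\infty$. If $\gamma$ is as in Definition~\ref{def:bottleneck}, then $\gamma$ and any geodesic $\alpha$ from $x$ to $y$ both miss $R$. The tree path from $x$ to $y$ is covered by the tree paths of the edges of $\gamma$, and also by those of $\alpha$. So Lemma~\ref{lem:chain} applies to it.

\subsection{The torsion-free case}
By Corollary~\ref{cor:li} the results of Section~\ref{sec:thin} apply to $G$. Let $A=(\partial,1-\pi)$ be as in Lemma~\ref{lem:b2}. Since $G$ acts freely and cocompactly on $X$, the operator $A$ is given by a matrix over $\Q G$.

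Let $Y$ be an invariant random thin set of density close to $1$. By Theorem~\ref{thm:thin}, $A$ is injective on the possibly infinite $2$-chains supported on triangles with vertices in $Y$. The rows of $A$, restricted to these triangles, are finitely supported and have trivial annihilator. So they span all finitely supported vectors. Thus for each such triangle $\sigma$ there are finitely supported cochains $c_\sigma,c'_\sigma$ with
\begin{equation}\label{eq:local}
\beta(\sigma)=\langle c_\sigma,\partial\beta\rangle+\langle c'_\sigma,(1-\pi)\beta\rangle
\end{equation}
for all $\beta$ supported on triangles in $Y$. Call $\sigma$ \emph{good} if its vertices lie in $Y$ and $c_\sigma$ can be chosen with support within distance $n$ of $\sigma$.

Geodesics from $x$ to adjacent vertices stay uniformly close. Hence a loop based at $x$ bounds a $2$-chain $\beta$ supported within a uniform distance of any chosen geodesics from $x$ to its vertices. There is therefore a constant $r_1$, depending only on $X$ and $\pi$, such that $\pi\beta$ is supported within $r_1$ of these geodesics. Let $R$ be the set of vertices within $r_1$ of a triangle that is not good. Its density is as small as we wish if $Y$ is dense enough and $n$ is large enough.

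Define linear maps on finite $1$-chains by
\[h(z)=\sum_{\sigma\text{ good}}\langle c_\sigma,z\rangle\,\sigma,\qquad p(z)=z-\partial h(z).\]
The support of $p(z)$ is within $n+2$ of that of $z$, and $\partial p(z)=\partial z$.

Let $\gamma$ be as in Definition~\ref{def:bottleneck}, and let $\alpha$ be a geodesic from $x$ to $y$. Fill the cycle $z=\gamma-\alpha$ by a chain $\beta$ as above, using initial segments of $\alpha$ for the vertices of $\alpha$. All the geodesics involved miss $R$, so $\pi\beta$ is supported on good triangles. Applying~\eqref{eq:local} to $\pi\beta$ gives $\pi\beta=h(z)$. Hence $z=\partial h(z)$, that is, $p(\gamma)=p(\alpha)$. This chain has boundary $y-x$, so its support contains a path from $x$ to $y$. That path lies within $n+2$ of both $\gamma$ and $\alpha$, and Lemma~\ref{lem:chain} completes the proof of Theorem~\ref{thm:existence}. \qed

\section{Free Subgroups with Small Frontier}\label{sec:free}

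From now on $G$ may have torsion and is assumed to have sparse bottlenecks. The \emph{frontier} $Y_\partial$ of a set $Y\subseteq G$ consists of the points of $Y$ having a neighbor outside $Y$. The goal of this section is the following.

\begin{prop}[Small frontier]\label{prop:folner}
For each $\epsilon>0$ there are a set $Y\subseteq G$, connected in $\Gamma$, and a free subgroup $H\leq G$ acting on $Y$ with finitely many orbits, such that $\Lambda Y$ is totally disconnected and $|H\backslash Y_\partial|\leq\epsilon\,|H\backslash Y|$.
\end{prop}

\subsection{Partitions whose hulls miss a sparse set}
The next proof uses correlated sampling (see~\cite{AS}). The idea of combining it with Hellinger distance, so as to pay only an $\ell^2$-norm, comes from the spherical cubes of~\cite{KORW}.

\begin{lem}[Avoiding a sparse set]\label{lem:foam}
There is a constant $C$ with the following property. For an invariant random set $R$ of density $\zeta$ there is a random partition of $G$, jointly invariant with $R$, such that:
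\begin{enumerate}
\item any two given neighbors lie in different classes with probability at most $C\sqrt\zeta$;
\item no geodesic between distinct points of one class meets $R$.
\end{enumerate}
\end{lem}
\begin{proof}
Condition on $R$ and let $W_R=R\times\F$. For $x\in G$ let $\mu_x$ be the product measure on $\{0,1\}^{W_R}$ under which the coordinate $w$ equals $1$ with probability $\sin^2(\frac\pi2f_w(x))$. Write $\Delta_w=f_w(x)-f_w(y)$. The Hellinger affinity of $\mu_x$ and $\mu_y$ is $\prod_w\cos(\frac\pi2\Delta_w)$, so their total variation distance $v$ satisfies
\[v^2\leq1-\prod_{w\in W_R}\cos^2(\tfrac\pi2\Delta_w)\leq\frac{\pi^2}4\sum_{w\in W_R}\Delta_w^2 .\]
When $x$ and $y$ are neighbors, the expectation of the last sum over $R$ is at most $\zeta\sum_{f\in\F}\|\nabla f\|^2$.

Choose a probability measure $\mu$ with respect to which every $\mu_x$ has a density $q_x$. Take a Poisson process of points $(\omega,u,t)$ with intensity $\mu\times du\times dt$ on $\{0,1\}^{W_R}\times(0,\infty)^2$. Let $x$ select the point with least $t$ among those with $u<q_x(\omega)$. Put two elements in the same class if they select the same point. Changing $\mu$ amounts to rescaling $u$, so the law of the partition does not depend on $\mu$. It is therefore equivariant in $R$.

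The point selected by $x$ has $\omega$ distributed as $\mu_x$. Two elements select the same point with probability
\[\frac{\int\min(q_x,q_y)\,d\mu}{\int\max(q_x,q_y)\,d\mu}\geq1-2v.\]
This gives (1). If $f_w(x)=0$ and $f_w(y)=1$ for some $w\in W_R$, then $x$ and $y$ almost surely select different points. Finally, turn each element within $r_0$ of $R$ into a class by itself. Then (2) holds by Lemma~\ref{lem:functions}, and (1) persists with a larger $C$.
\end{proof}

\subsection{An undistorted forest}
We use the theorem of Chen, Poulin, Tao and Tserunyan~\cite{CPTT}: the connectedness relation of a locally finite Borel graph whose components are quasi-isometric to trees is treeable.

\begin{lem}[Forest]\label{lem:forest}
For each $\epsilon>0$ there are numbers $L,M$ and an invariant random forest $\mathfrak F$ with vertex set $G$ such that:
\begin{enumerate}
\item with probability greater than $1-\epsilon$, the component of $1$ contains $S$;
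\item $d(x,y)/L\leq d_{\mathfrak F}(x,y)\leq M\,d(x,y)$ for all $x,y$ in one component.
\end{enumerate}
\end{lem}
\begin{proof}
Take $R$ and $n$ from Definition~\ref{def:bottleneck}, with $\zeta$ small. Apply Lemma~\ref{lem:foam} to the $\delta$-neighborhood of $R$, and divide each class into its connected components in $\Gamma$. For small $\zeta$, the component of $1$ contains $S$ with probability greater than $1-\epsilon$.

Let $K$ be one of these components. Join the consecutive points of a sequence $x=x_0,\dots,x_k=y$ in $K$ by geodesics. By slimness of triangles, the resulting path satisfies the hypothesis of Definition~\ref{def:bottleneck}, unless $K$ is a single point. Hence:
\begin{equation}\label{eq:neck}
\text{if all } d(x_i,x_{i+1})\leq L, \text{ then } [x,y] \text{ lies within } n+L \text{ of } \{x_0,\dots,x_k\}.
\end{equation}
Let $K'$ be the graph on $K$ that joins points at distance at most $2n+3$. By~\eqref{eq:neck} with $L=1$, we have $d_{K'}\leq d\leq(2n+3)\,d_{K'}$ on $K$. So geodesics of $K'$ are uniformly close to geodesics of $\Gamma$. By~\eqref{eq:neck} again, every path in $K'$ passes uniformly close to each point of a $K'$-geodesic with the same endpoints. By Manning's bottleneck criterion~\cite{Ma}, $K'$ is quasi-isometric to a tree. Take the product of the underlying probability space with a Bernoulli shift, to make the action free, and apply~\cite{CPTT}. We obtain an invariant random forest $\mathfrak T$ whose components are the sets $K$.

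Delete the edges of $\mathfrak T$ whose endpoints are more than $L$ apart in $\Gamma$. Then delete all edges at each vertex $x$ for which some $y$ in the same $\mathfrak T$-component has $d(x,y)\leq2(n+L)+1$ and $d_{\mathfrak T}(x,y)>M$. Call the result $\mathfrak F$. The $\mathfrak T$-paths from $1$ to the points of $S$ are finite whenever they exist. So (1) holds if $L$ is large and then $M$ is large.

The first inequality in (2) is clear. For the second, apply~\eqref{eq:neck} to the $\mathfrak F$-path from $x$ to $y$. It gives $d(x,y)+1$ vertices of that path, starting at $x$ and ending at $y$, with consecutive ones at distance at most $2(n+L)+1$. Their consecutive $\mathfrak F$-distances are then at most $M$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:folner}}
We approximate the forest by a finite graph, using matching equations as in the work of Bowen~\cite{Bw} and Elek~\cite{El}.

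Orient the edges of $\mathfrak F$ independently at random, and label an edge from $x$ to $y$ by $x^{-1}y$. Fix a large $r\geq M$. A \emph{type} is an isomorphism class of rooted labeled tree that occurs with positive probability as the $r$-ball of $\mathfrak F$ about $1$. There are finitely many types. Reading labels from the root places the vertices of a type in $G$. A type is \emph{full} if it has a vertex at each element of $S$. By Lemma~\ref{lem:forest}, the types that are not full have total probability less than $\epsilon$.

Each edge at the root of a type determines a triple, consisting of its label and the $(r-1)$-balls about its initial and terminal vertices. By invariance, the types in which a given triple is outgoing have the same total probability as those in which it is incoming. These are linear equations with integer coefficients. They therefore have a solution $(m_\tau)$ in positive integers in which the types that are not full have proportion less than $\epsilon$.

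Take $m_\tau$ vertices of each type $\tau$, and pair outgoing with incoming edges that have the same triple. Some component $\Theta$ of the resulting finite graph has a proportion less than $\epsilon$ of vertices that are not full. By induction on $k\leq r$, the $k$-ball about each vertex of the universal cover $\widetilde\Theta$ agrees with the $k$-ball of its type.

Reading labels gives a homomorphism $\pi_1\Theta\to G$ and an equivariant map from the vertices of $\widetilde\Theta$ to $G$. This map satisfies the inequalities of Lemma~\ref{lem:forest}(2) for pairs at distance at most $r$. Local quasigeodesics in a hyperbolic space are quasigeodesics~\cite[Ch.~3]{CDP}. So for large $r$ the map is an injective quasi-isometric embedding. Thus $\pi_1\Theta$ embeds as a quasiconvex free subgroup $H_1$, and the image $Y_1$ of the vertex set has totally disconnected limit set. Full vertices are not in the frontier of $Y_1$.

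The $\Gamma$-components of $Y_1$ fall into finitely many $H_1$-orbits. By averaging, some component $Y$ and its stabilizer $H$ in $H_1$ satisfy the required inequality. \qed

\section{Walls}\label{sec:walls}

Let $Y$ and $H$ be as in Proposition~\ref{prop:folner}, and let $U$ be a component of $\Gamma-Y$. Let $K_U$ be the union of the edges joining $U$ to $Y$. Let $\partial^\circ U$ be the open set of points of $\partial G$ having a neighborhood whose vertices all lie in $U$. Geodesics between points near $\xi\in\partial G$ stay near $\xi$. So the sets $\partial^\circ U$ partition $\partial G-\Lambda Y$.

\begin{lem}[Frontier components]\label{lem:frontier}
The graph $K_U$ is connected and quasiconvex, and the stabilizer of $U$ in $H$ acts cocompactly on it.
\end{lem}
\begin{proof}
Suppose $K_U$ has more than one component. A triangle of $X$ contains either no edge of $K_U$ or exactly two, and these two meet. So the edges of one component form a cocycle mod $2$. Since $U$ and its complement are connected, some loop crosses this component exactly once. This contradicts the simple connectivity of $X$.

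There are finitely many $H$-orbits of edges leaving $Y$, which gives cocompactness. The stabilizer is then finitely generated, and it is quasiconvex by Proposition~\ref{prop:lqc}.
\end{proof}

\subsection{Cutting continua}
The dimension count below is in the spirit of Gaboriau's work on harmonic Dirichlet functions and percolation~\cite{Ga}.

\begin{prop}[Continua are cut]\label{prop:cut}
If $\epsilon$ is small enough, then every continuum $Z\subseteq\partial G$ has a translate meeting two different sets $\partial^\circ U$.
\end{prop}

\begin{lem}[Cheap rays]\label{lem:rays}
There are constants $C_1$ and $r_2$ with the following property. Let $\xi$ and $\xi'$ be points of a continuum $Z$ that are joined by a geodesic through $1$, and let $\omega\in\ell^2(E)$. Then there is a geodesic ray $\rho$ from $1$ to a point of $Z$ such that $\sum_{e\in\rho}|\omega(e)|\leq C_1\|\omega\|$, and $(\xi|x)\geq r_0$ for all $x\in\rho$ with $|x|\geq r_2$.
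\end{lem}
\begin{proof}
Use a visual metric with parameter $a$. The distance from $\xi$ to $\xi'$ is bounded below. So for a small uniform $t_0$ and each $t\in[0,t_0]$, the connected set $Z$ has a point at distance $t$ from $\xi$. Choose a ray $\rho_t$ from $1$ to such a point, measurably in $t$. For small $t_0$ and large $r_2$ all of these rays satisfy the last condition.

Let $t$ be uniformly distributed and let $p(e)=\Prob(e\in\rho_t)$. The endpoints of the rays through an edge at distance $k$ from $1$ form a set of diameter $O(e^{-ak})$, so $p(e)=O(e^{-ak})$. The values of $p$ on the edges at distance $k$ sum to $1$. Hence $\|p\|\leq C_1$ for a uniform $C_1$, and the expected value of $\sum_{e\in\rho_t}|\omega(e)|$ is at most $C_1\|\omega\|$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cut}]
Let $E_0\subseteq E$ be the set of edges with exactly one endpoint in $Y$. It has at most $2|S|\epsilon\,|H\backslash Y|$ orbits. Let $\mathcal C\subseteq\ell^2(E)$ be the closed subspace of gradients, and let $\mathcal C_0$ consist of those that vanish on $E_0$. Let $P$ be the projection onto the orthogonal complement of $\mathcal C_0$ in $\mathcal C$. Restriction to $E_0$ is injective on this complement, so its dimension over $H$ is at most $|H\backslash E_0|$. Since $\nabla f_w=B^*\delta_w$, inequality~\eqref{eq:HS} gives
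\[\sum_{g\in H\backslash Y}\ \sum_{f\in\F}\bigl\|P\nabla f_{(g,f)}\bigr\|^2\leq2|S|\,\|B\|^2\,\epsilon\,|H\backslash Y| .\]
The proportion of points of $H\backslash Y$ within $r_2$ of the frontier is also $O(\epsilon)$. So for small $\epsilon$ there is $g\in Y$ such that the $r_2$-ball about $g$ lies in $Y$ and $\|P\nabla f_{(g,f)}\|\leq1/4C_1$ for all $f\in\F$. Translating $Y$, we may assume that $g=1$.

Translate $Z$ so that two of its points $\xi_0,\xi_1$ are joined by a geodesic through $1$. Let $f\in\F$ be the function that Lemma~\ref{lem:functions} provides for this pair. Define $\psi$ by $\nabla\psi=\nabla f-P\nabla f$ and $\psi(1)=f(1)$. Then $\nabla\psi\in\mathcal C_0$, so $\psi$ is constant on each $K_U$ by Lemma~\ref{lem:frontier}. Apply Lemma~\ref{lem:rays} with $\omega=P\nabla f$ to obtain rays $\rho_0$ and $\rho_1$ ending in $Z$ along which $|\psi-f|\leq\frac14$. Outside the $r_2$-ball we then have
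\begin{equation}\label{eq:gap}
\psi\leq\tfrac14\ \text{ on }\rho_0,\qquad\psi\geq\tfrac34\ \text{ on }\rho_1 .
\end{equation}

Since $\Lambda Y$ is totally disconnected and each nonempty open subset of $Z$ contains a continuum, $Z-\Lambda Y$ is dense in $Z$. Suppose it lies in a single set $\partial^\circ U$, and let $\kappa$ be the value of $\psi$ on $K_U$. Let $\rho$ be one of the two rays and let $\xi$ be its endpoint.

If $\xi\notin\Lambda Y$, then $\rho$ eventually lies in $U$, and it enters $U$ along an edge of $K_U$. So $\psi$ takes the value $\kappa$ on $\rho$ outside the $r_2$-ball.

If $\xi\in\Lambda Y$, then $\xi$ is a limit of points of $Y$ and, by density, of points of $U$. Geodesics between such points meet $K_U$, so $\xi\in\Lambda K_U$. As $K_U$ is quasiconvex, $\rho$ stays within a bounded distance of $K_U$. As $\nabla\psi$ tends to zero at infinity, $\psi$ tends to $\kappa$ along $\rho$.

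In all cases~\eqref{eq:gap} yields $\kappa\leq\frac14$ and $\kappa\geq\frac34$, a contradiction.
\end{proof}

\subsection{Conclusion of the proof of Theorem~\ref{thm:criterion}}
We use two results of Groves and Manning about a hyperbolic group acting cocompactly on a $CAT(0)$ cube complex~\cite[Thms.~A and~D]{GM}. First, if the hyperplane stabilizers are quasiconvex then so are the cell stabilizers. Second, if the cell stabilizers are quasiconvex and virtually special then the group is virtually special.

A hyperbolic group with totally disconnected boundary is virtually free, so we may assume that $\partial G$ contains a continuum. Choose $Y$ satisfying Proposition~\ref{prop:cut}. Then at least two of the sets $\partial^\circ U$ are nonempty. Declare the $G$-translates of the partitions $\{U,G-U\}$ with $\partial^\circ U\neq\emptyset$ to be walls. Both sides of such a wall contain points arbitrarily far from $K_U$. There are finitely many orbits of walls, and by Lemma~\ref{lem:frontier} their stabilizers are quasiconvex and act cocompactly on the corresponding translates of the graphs $K_U$. By Sageev's theorem~\cite{Sa}, $G$ acts cocompactly on the dual $CAT(0)$ cube complex. So the cell stabilizers are quasiconvex.

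Let $V$ be a cell stabilizer, and suppose that $\Lambda V$ contains a continuum. After conjugating $V$, its limit set meets $\partial^\circ U$ and $\partial^\circ U'$ for some $U\neq U'$. We argue as in~\cite{BW}. The pairs of fixed points of infinite order elements of $V$ are dense in $\Lambda V\times\Lambda V$. So there are $v\in V$ and $n_0$ with $v^n\in U$ and $v^{-n}\notin U$ for all $n\geq n_0$. The walls $v^j\{U,G-U\}$ are then distinct, and those with $|j|\leq n-n_0$ separate $v^{-n}$ from $v^n$. Thus $v$ has unbounded orbits in the cube complex, although it stabilizes a cell.

This contradiction shows that each cell stabilizer has totally disconnected boundary. It is therefore virtually free, and in particular virtually special. Hence $G$ is virtually special. Together with Theorem~\ref{thm:existence}, this also proves Theorem~\ref{thm:main}. \qed

\end{document}
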